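\documentclass[12pt,a4paper,oneside,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lk}{Lk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\gen}[1]{\langle #1 \rangle}

\title[Hyperbolicity is not a profinite property]{Hyperbolicity is not a profinite property of finitely presented groups}
\author{Claude}
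\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a residually finite hyperbolic group $\Gamma$ which has the same finite quotients as infinitely many pairwise non-isomorphic finitely presented groups, none of them hyperbolic. These groups are subgroups of $\Gamma$, and their inclusions induce isomorphisms of profinite completions. We can take $\Gamma$ to be the fundamental group of a compact negatively curved cube complex of dimension $3$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Context and related results}

The \emph{profinite genus} of a finitely generated residually finite group is the set of isomorphism types of such groups which share its profinite completion. Two lines of research meet in this paper. One asks which groups have infinite genus, and in particular whether negative curvature prevents it. The other asks how complicated a finitely presented subgroup of a hyperbolic group can be.

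\subsubsection{Groups of infinite genus}

Pickel found in \cite{Pickel} infinitely many finitely presented metabelian groups in one genus. Another source of examples are \emph{Grothendieck pairs}, that is, proper inclusions $P<\Gamma$ of residually finite groups which induce an isomorphism $\widehat P\to\widehat\Gamma$. Platonov and Tavgen \cite{PT} found finitely generated ones in a product of two free groups. Bridson and Grunewald \cite{BG} answered Grothendieck's question by finding finitely presented ones in a product of two hyperbolic groups, and Bridson \cite{Bridson16} showed that one such product can contain infinitely many. Piwek \cite{Piwek} obtained infinite families of groups of type $F$ of the form $N\rtimes_\varphi F_m$, by keeping the image of $\varphi$ fixed and varying $\varphi$ itself. All of these constructions rely on commuting infinite subgroups. In the last one, for instance, $\ker\varphi$ is non-trivial and commutes with $N$.

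In the presence of negative curvature the evidence has pointed the other way. Hyperbolicity is detected by the profinite completion among closed $3$-manifold groups \cite{WZ} and among free-by-cyclic groups \cite{HK}. Finite-volume hyperbolic $3$-manifold groups have finite genus among $3$-manifold groups \cite{Liu}; see also \cite{Xu}. The complex hyperbolic lattices of Stover \cite{Stover} which share a completion come in finite families.

A hyperbolic group can contain a finitely generated Grothendieck subgroup. One takes the kernel in Wise's version \cite{Wise} of the Rips construction \cite{Rips}, applied to a suitable group with no finite quotients; see \cite{BG}, and \cite{FF} for a recent application. These kernels are not finitely presented, and the distinction matters: there are groups which are profinitely rigid among finitely presented groups but have infinite genus \cite[Theorem D]{Bridson25}. To our knowledge the literature contains no hyperbolic group with a finitely presented Grothendieck subgroup, and no residually finite hyperbolic group sharing its completion with a finitely presented residually finite group which is not hyperbolic.

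\subsubsection{Finitely presented subgroups of hyperbolic groups}

Gersten \cite{Gersten} proved that in a hyperbolic group of cohomological dimension $2$ every finitely presented subgroup is hyperbolic. Brady \cite{Brady} showed that this fails in dimension $3$, using a branched cover of a product of three graphs. Lodha \cite{Lodha} and Kropholler \cite{Kropholler} gave variants built from bipartite graphs without $4$-cycles, and examples in all higher dimensions appear in \cite{IMN}. The subgroups in these papers are kernels of maps to $\Z$. They are therefore closed in the profinite topology, whereas a Grothendieck subgroup has to be dense.

\subsection{Original results}

Theorem~\ref{intro:general} is a general construction whose input is a group $Q$ of type $F_3$. Theorem~\ref{intro:main} is what it gives for Higman's group.

\begin{thmx}\label{intro:general}
Let $Q$ be an infinite group of type $F_3$. There is a compact non-positively curved cube complex of dimension $3$ whose fundamental group $\Gamma$ is hyperbolic and residually finite, together with surjections $\pi\colon\Gamma\to Q$, $\tau\colon\Gamma\to F_m$ and $\varphi_q\colon F_m\to Q$ for $q\in Q$, such that the subgroups
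\[
P_q=\{\gamma\in\Gamma \mid \pi(\gamma)=\varphi_q(\tau(\gamma))\}
\]
are finitely presented and pairwise non-conjugate, and $H_3(P_q;\Q)$ is infinite-dimensional for every $q$.

If moreover $Q$ has no non-trivial finite quotients and $H_2(Q;\Z)=0$, then every $\widehat{P_q}\to\widehat\Gamma$ is an isomorphism, and each isomorphism type occurs among the $P_q$ only finitely often.
\end{thmx}

\begin{thmx}\label{intro:main}
There is a torsion-free, residually finite hyperbolic group $\Gamma$ of cohomological dimension $3$ containing infinitely many pairwise non-isomorphic finitely presented subgroups, none of them hyperbolic, whose inclusions induce isomorphisms of profinite completions.

In particular, hyperbolicity is not a profinite property of finitely presented residually finite groups.
\end{thmx}

By Gersten's theorem the dimension in Theorem~\ref{intro:main} cannot be lowered. Our subgroups are not of type $FP_3$. We do not settle whether a residually finite hyperbolic group can have infinite genus among hyperbolic groups, or among groups of type $F$.

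The group $\Gamma$ maps onto a product $H\times F_m$, where $H$ is an extension of $Q$ with finitely generated kernel $N$. The $P_q$ are the preimages of fibre products $N\rtimes F_m$, which we vary by changing the surjection $F_m\to Q$, following the idea of \cite{Piwek}. We remove the flats of $H\times F_m$ by branching along three skew edges of a cube, which is Brady's idea \cite{Brady}, and we use graphs without $4$-cycles as in \cite{Lodha,Kropholler}. The main difficulty is to show that finite presentability survives the branching. Those papers use Morse theory for a map to $\Z$. We replace it with an algebraic induction which works for any $Q$, and which starts from the 1-2-3 Theorem \cite{BBMS,BHMS}.

\subsection{How this paper is structured}

Section~\ref{sec:profinite} collects the results that we use to compare completions and to tell subgroups apart. Section~\ref{sec:relations} sets up a way of measuring how many relations of the kernel of an extension are known to hold. Section~\ref{sec:squares} builds square complexes whose fundamental groups map onto $Q$, and Section~\ref{sec:hyperbolic} assembles them into $\Gamma$. Section~\ref{sec:fp} proves finite presentability. The main theorems are deduced in Section~\ref{sec:final}.

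\section{Auxiliary results on profinite completions}\label{sec:profinite}

A homomorphism $P\to\Gamma$ induces an isomorphism $\widehat P\to\widehat\Gamma$ if and only if the map $\Hom(\Gamma,E)\to\Hom(P,E)$ is a bijection for every finite group $E$. Our supply of such homomorphisms comes from \cite[Lemma 5.2]{BG}.

\begin{proposition}\label{prop:BG}
Let $1\to N\to G\to Q\to1$ be exact, with $N$ finitely generated and $Q$ finitely presented. If $Q$ has no non-trivial finite quotients and $H_2(Q;\Z)=0$, then $\widehat N\to\widehat G$ is an isomorphism.
\end{proposition}

To distinguish subgroups we use the following theorem of Delzant \cite{Delzant}; see also \cite{RS}.

\begin{theorem}\label{thm:delzant}
A hyperbolic group contains only finitely many conjugacy classes of subgroups isomorphic to a given finitely presented one-ended group.
\end{theorem}

\begin{lemma}\label{lem:oneended}
Let $\Gamma$ be a torsion-free, finitely presented, residually finite group with an infinite, finitely generated normal subgroup of infinite index. Let $P<\Gamma$ be finitely presented and non-cyclic, with $\widehat P\cong\widehat\Gamma$. Then $P$ is one-ended.
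\end{lemma}

\begin{proof}
The normal subgroup forces the first $\ell^2$-Betti number of $\Gamma$ to vanish \cite[Th\'eor\`eme 6.8]{Gaboriau}. By L\"uck's approximation theorem this number is a profinite invariant of finitely presented residually finite groups \cite[Corollary 3.3]{BCR}, so it vanishes for $P$ too. It is at least $1$ for a free product of two infinite groups. As $P$ is torsion-free and non-cyclic, Stallings' theorem shows that it has one end.
\end{proof}

\section{Relations in the kernel of an extension}\label{sec:relations}

From now on $Q$ is a group of type $F_3$. We fix a finite generating set $S$ of $Q$, with $1\in S=S^{-1}$, such that every relation among the elements of $S$ is a consequence of those of length at most $4$. A triangular presentation of $Q$ provides one. We write $\ad_g$ for the map $x\mapsto gxg^{-1}$.

In this section $1\to N\to H\to Q\to1$ is exact, $H$ is finitely presented and $N$ is finitely generated. Usually $N$ is not finitely presented, but its relations can be generated from finitely many by applying endomorphisms.

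\begin{definition}\label{def:chart}
A \emph{chart} $(\Phi,\psi,\cR)$ for $N$ consists of the following.
\begin{itemize}
\item A finitely generated free group $\Phi$ with a surjection $\Phi\to N$, whose kernel we call $K$.
\item For each $s\in S$, an endomorphism $\psi_s$ of $\Phi$ which induces on $N$ the conjugation $\ad_{\tilde s}$ by some lift $\tilde s\in H$ of $s$. For a word $w=s_1\cdots s_n$ in $S$ we put $\psi_w=\psi_{s_1}\circ\dots\circ\psi_{s_n}$.
\item A finite set $\cR\subset K$ such that $K$ is the normal closure of $\bigcup_w\psi_w(\cR)$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:chart}
Any $\Phi$ and $\psi$ as in the first two items can be completed to a chart.
\end{proposition}

\begin{proof}
Let $F(S)$ be the free group on the set $S$, acting on $N$ through the lifts $\tilde s$. Then $N\rtimes F(S)$ is isomorphic to the fibre product of $H\to Q$ and $F(S)\to Q$. The asymmetric 1-2-3 Theorem \cite[Theorem B]{BHMS} says that the fibre product of two surjections from finitely presented groups onto a group of type $F_3$ is finitely presented, provided one kernel is finitely generated. So $N\rtimes F(S)$ is finitely presented.

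For finite $\cR\subset K$ let $N_\cR$ be the quotient of $\Phi$ by the normal closure of $\bigcup_w\psi_w(\cR)$. Every $\psi_s$ descends to $N_\cR$. So does the composite $\chi_s$ of $\psi_{s^{-1}}$ with an inner automorphism of $\Phi$, which we choose so that $\chi_s$ induces $\ad_{\tilde s}^{-1}$ on $N$. Suppose that $\cR$ contains $\psi_s\chi_s(y)y^{-1}$ and $\chi_s\psi_s(y)y^{-1}$ for all $s\in S$ and all basis elements $y$. Then the $\psi_s$ induce automorphisms of $N_\cR$. As $\cR$ grows, the groups $N_\cR\rtimes F(S)$ form a directed system of finitely generated groups and surjections with limit $N\rtimes F(S)$. The limit is finitely presented, so it is attained for some $\cR$.
\end{proof}

\begin{definition}
Given a chart, a homomorphism $f$ from $\Phi$ to any group \emph{has depth $n$} if $f\psi_w(\cR)=1$ for all words $w$ of length at most $n$.
\end{definition}

Thus $f$ has depth $n+1$ if and only if $f(\cR)=1$ and every $f\psi_s$ has depth $n$. Depth is unaffected by composing $f$ with an inner automorphism of its target. Any finite subset of $K$ is killed by all homomorphisms of large enough depth, and $f$ factors through $N$ if and only if it has every depth.

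A change of chart costs a bounded amount of depth.

\begin{proposition}\label{prop:compare}
Let $(\Phi,\psi,\cR)$ and $(\Phi',\psi',\cR')$ be charts, and let $\theta\colon\Phi\to\Phi'$ lift the identity of $N$. There is $d\ge0$ such that, whenever $f\colon\Phi'\to G$ has depth $n+d$, the map $f\theta$ has depth $n$.
\end{proposition}

\begin{proof}
Two lifts of $s$ differ by an element of $N$. So there is $g_s\in\Phi'$ such that $\theta\psi_s$ and $\ad_{g_s}\psi'_s\theta$ agree modulo $K'=\ker(\Phi'\to N)$. Choose $d$ so that every $f$ of depth $d$ kills $\theta(\cR)$ and satisfies
\begin{equation}\label{eq:compare}
f\theta\psi_s=\ad_{f(g_s)}\circ(f\psi_s')\theta\qquad\text{for all } s\in S.
\end{equation}
This is possible, since it asks $f$ to kill finitely many elements of $K'$.

We induct on $n$, the case $n=0$ being clear. If $f$ has depth $n+1+d$, then $f\psi'_s$ has depth $n+d$. By induction and \eqref{eq:compare}, $f\theta\psi_s$ has depth $n$ for every $s$. Hence $f\theta$ has depth $n+1$.
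\end{proof}

\section{Square complexes over $Q$}\label{sec:squares}

We need a version of the Rips construction with good control over hyperplanes. A version for square complexes appears in \cite{HW}, but it is easier to obtain the properties we want directly.

\subsection{The complex $Z$}

Let $\Sigma$ consist of two copies of every quadruple $(s_0,s_1,s_2,s_3)\in S^4$ with $s_0s_1s_2s_3=1$ in $Q$. We call the two copies \emph{twins}. Assign distinct powers of two $\lambda_\sigma$ to the elements $\sigma\in\Sigma$, and choose a prime $\nu>3$ larger than every $2\lambda_\sigma$. Then
\begin{equation}\label{eq:sidon}
\lambda_{\sigma_1}+\lambda_{\sigma_3}\equiv\lambda_{\sigma_2}+\lambda_{\sigma_4}\pmod\nu
\quad\Longrightarrow\quad \sigma_1\in\{\sigma_2,\sigma_4\}.
\end{equation}

The square complex $Z$ has four vertices $v_k$, for $k\in\Z/4$. For each $s\in S$ and $i\in\Z/\nu$ it has an edge $e(k,s,i)$ from $v_k$ to $v_{k+1}$, with \emph{side} $k$, \emph{label} $s$ and \emph{index} $i$. For each $\sigma=(s_0,s_1,s_2,s_3)\in\Sigma$ and $i\in\Z/\nu$ it has a square $(\sigma,i)$ with boundary
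\[
e(0,s_0,i)\;e(1,s_1,i+\lambda_\sigma)\;e(2,s_2,i+2\lambda_\sigma)\;e(3,s_3,i+3\lambda_\sigma).
\]
Every edge lies in at least two squares. Passing from side $k$ of a square to side $k+1$ changes the index by $\kappa_k\lambda_\sigma$, where $\kappa_0=\kappa_1=\kappa_2=1$ and $\kappa_3=-3$.

Let $I=[0,1]$. Sending $v_0,v_1,v_2,v_3$ to $(0,0),(1,0),(1,1),(0,1)$ gives a map $Z\to I^2$ which is injective on each cell. The preimages of $\{\frac12\}\times I$ and $I\times\{\frac12\}$ are the two \emph{walls} of $Z$.

Multiplying labels defines a surjection $\pi\colon\pi_1Z\to Q$. Let $\overline Z$ be the corresponding cover. Its vertices are the pairs $(v_k,q)$, and an edge labelled $s$ lifts to edges from $(v_k,q)$ to $(v_{k+1},qs)$.

\begin{proposition}\label{prop:Z}
The complex $Z$ has the following properties.
\begin{enumerate}
\item Each vertex link is a bipartite graph of girth at least $6$.
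\item The preimage in $\overline Z$ of each wall is connected.
\item The kernel of $\pi$ is finitely generated.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The link of $v_{k+1}$ is bipartite, its two parts being the edges of sides $k$ and $k+1$. For a given $\sigma$, an edge of $Z$ lies in at most one square $(\sigma,i)$. So consecutive edges of a cycle in the link come from different elements of $\Sigma$. Adding up the changes of index, a $2$-cycle would give $\lambda_{\sigma_1}\equiv\lambda_{\sigma_2}$, and a $4$-cycle would contradict \eqref{eq:sidon}.

(2) Consider the wall crossing sides $0$ and $2$. The other is treated by shifting all sides by one. The vertices of its preimage are the lifts $[s,i,q]$ of $e(0,s,i)$ ending at $(v_1,q)$, and the lifts $[s,i,q]'$ of $e(2,s,i)$ starting at $(v_2,q)$. The lifts of the square $(\sigma,i)$ join $[s_0,i,q]$ to $[s_2,i+2\lambda_\sigma,qs_1]'$.

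Crossing a square and returning through a square of the twin changes only the index, and changes it by a non-zero amount. As $\nu$ is prime, the component of a vertex does not depend on its index, which we now omit. The quadruples
\[
(s,1,1,s^{-1}),\qquad (1,1,s,s^{-1}),\qquad (1,s,1,s^{-1})
\]
join $[s,q]$ to $[1,q]'$, $[1,q]$ to $[s,q]'$, and $[1,q]$ to $[1,qs]'$ respectively. Since $S$ generates $Q$, there is only one component.

(3) Collapse the tree formed by $e(0,1,0)$, $e(1,1,0)$ and $e(2,1,0)$, so that the edges define generators $g(k,s,i)$ of $\pi_1Z$. Let $N_0\le\ker\pi$ be generated by those with label $1$. We show that $N_0=\ker\pi$.

A square with labels $s,s^{-1},1,1$ on sides $k,\dots,k+3$ gives
\[
N_0\,g(k,s,i)=N_0\,g(k+1,s^{-1},i+\kappa_k\lambda_\sigma)^{-1}.
\]
Comparing $\sigma$ with its twin, we see that the cosets $N_0\,g(k,s,i)$ and $N_0\,g(k+1,s^{-1},i)^{-1}$, for all $i$, are one and the same coset $C(k,s)$. The squares with labels $s,1,s^{-1},1$ on sides $k,\dots,k+3$ now give
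\[
C(k,s)\,g(k+1,1,i)=C(k+1,s)\qquad\text{for all } i.
\]
Taking the three collapsed edges shows that $C(k,s)=C_s$ does not depend on $k$. Taking all $k$ and $i$ then shows that $C_sN_0=C_s$.

Every generator and every inverse of a generator lies in some $C_s$, so $N_0$ is normal. The quotient $\pi_1Z/N_0$ is generated by the $C_s$. These satisfy $C_1=1$, and hence all the relations of length at most $4$ which hold in $Q$. So $\pi_1Z/N_0\to Q$ is an isomorphism.
\end{proof}

\subsection{Thickening the walls}

A \emph{typed set} is a finite set $A$ with a surjection $\varepsilon\colon A\to\{0,1\}$. Let $T_A$ be the star with centre $o$ and set of leaves $A$. Map it linearly to $I$ by $o\mapsto\frac12$ and $a\mapsto\varepsilon(a)$. For typed sets $A$ and $B$ we form the fibre product
\[
Z(A,B)=Z\times_{I^2}(T_A\times T_B),
\]
and we define $\overline Z(A,B)$ from $\overline Z$ in the same way. The squares of $Z(A,B)$ are copies of quarters of squares of $Z$. If $|A|=|B|=2$, then $Z(A,B)$ is a subdivision of $Z$.

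Type-preserving maps of typed sets induce maps of these complexes over $Z$. We use the base point $(\xi_0,o,o)$, where $\xi_0$ is the centre of a fixed square, so these maps preserve base points. We write $\pi$ also for the composite $\pi_1Z(A,B)\to\pi_1Z\to Q$, and $N(A,B)$ for its kernel.

\begin{proposition}\label{prop:thick}
The complex $\overline Z(A,B)$ is connected, and its fundamental group $N(A,B)$ is finitely generated.

There is a subgroup $W\le\pi_1Z(A,B)$ with $\pi(W)=Q$ such that $N(A,B)$ is a free product of $W$-invariant subgroups $L_a$, $a\in A$, amalgamated along $R=W\cap N(A,B)$. The group $W$ does not depend on $A$. The group $L_a$, with its subgroup $R$ and its $W$-action, depends only on $B$ and $\varepsilon(a)$, compatibly with type-preserving maps of $A$. The same holds with the roles of $A$ and $B$ exchanged.
\end{proposition}

\begin{proof}
Let $Z(o,B)$ and $Z(a,B)$ be the parts of $Z(A,B)$ lying over $o$ and over the edge $[o,a]$ of $T_A$. We use bars for their preimages in $\overline Z(A,B)$. The graph $\overline Z(o,B)$ is a union of copies of the preimage of a wall of $Z$, one for each two-element typed subset of $B$, and all of them contain the base point. It is therefore connected by Proposition~\ref{prop:Z}(2).

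The complex $Z(a,B)$ is the mapping cylinder of a surjective map from $Z(o,B)$ to the graph lying over the leaf $a$. This map is an immersion, because the links of $Z$ have no $2$-cycles. Hence $\overline Z(a,B)$ is connected, and $Z(o,B)\to Z(a,B)$ is $\pi_1$-injective. Put $W=\pi_1Z(o,B)$ and $L_a=\pi_1\overline Z(a,B)$. Van Kampen's theorem gives the amalgam, and $Z(a,B)$ depends only on $B$ and the type of $a$.

The amalgam shows that $N(A,B)$ is generated by the subgroups $N(A',B)$, where $A'$ runs over the two-element typed subsets of $A$. In the same way $N(A',B)$ is generated by finitely many subgroups $N(A',B')$ with $|B'|=2$. These are finitely generated by Proposition~\ref{prop:Z}(3).
\end{proof}

\section{The hyperbolic group and its subgroups}\label{sec:hyperbolic}

\subsection{Gluing along lines}

Let $J=\{0,1,2,3\}$, where $0,1$ have type $0$ and $2,3$ have type $1$. Let $p\ge5$ be a prime, to be chosen in Section~\ref{sec:final}, and let $A=J\times\F_p$, typed by its first coordinate. For $\mu,c\in\F_p$, the \emph{line} of \emph{slope} $\mu$ and intercept $c$ is the type-preserving injection
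\[
\ell_{\mu,c}\colon J\to A,\qquad j\mapsto(j,\mu j+c).
\]
We also think of a line as a set of four points. Two distinct lines share at most one point, so the incidence graph $\Lambda$ of points and lines has girth at least $6$. The lines of a given slope partition $A$.

\begin{lemma}\label{lem:lines}
Let $\mu\neq\mu'$ and $\varepsilon\in\{0,1\}$. Any two lines with slopes in $\{\mu,\mu'\}$ are joined by a chain of such lines in which consecutive members share a point of type $\varepsilon$.
\end{lemma}

\begin{proof}
Let $j=2\varepsilon$. The line of slope $\mu'$ which meets $\ell_{\mu,c}$ in $\{j\}\times\F_p$ meets $\ell_{\mu,c+\mu'-\mu}$ in $\{j+1\}\times\F_p$. Every line of slope $\mu'$ arises in this way, and $\mu'-\mu$ generates $\F_p$.
\end{proof}

We build a cube complex $X$ from the disjoint union of $Z(A,J)$ and $Z(J,A)$. For each line $\ell$ we attach a copy of $Z(J,J)\times[0,1]$. Its end at $0$ is glued to $Z(A,J)$ by the map induced by $(\ell,\mathrm{id})$, and its end at $1$ is glued to $Z(J,A)$ by the map induced by $(\mathrm{id},\ell)$. Put $\Gamma=\pi_1X$.

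\begin{proposition}\label{prop:curvature}
The cube complex $X$ is non-positively curved, and it also carries a locally $\CAT(-1)$ metric. The group $\Gamma$ is torsion-free, hyperbolic and residually finite.
\end{proposition}

\begin{proof}
Map each star to $[0,1]$ by sending the centre to $0$ and the leaves to $1$. Together with the interval coordinate, this gives a map $X\to[0,1]^3$ which is a homeomorphism on every $3$-cube. We compute the links of the vertices $(\xi,\alpha,\beta)$ of $Z(A,J)$, according to their images in the cube.
\begin{itemize}
\item Over $(1,1,0)$, the point $\xi$ is a vertex of $Z$ and $\alpha$ is a leaf. The link is the join of $\Lk(\xi,Z)$ with the set of lines through $\alpha$.
\item Over $(0,1,0)$, the point $\xi$ is the midpoint of an edge. The link is the join of $\Lambda$ with the set of squares containing that edge.
\item Over $(0,0,0)$, the point $\xi$ is the centre of a square. The link is the join of $\Lambda$ with $J$.
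\item Over $(1,0,0)$, the point $\xi$ is the midpoint of an edge and $\alpha$ is a leaf. The link is the join of three discrete sets: the squares containing that edge, $J$, and the lines through $\alpha$.
\end{itemize}
The vertices of $Z(J,A)$ are described by exchanging the first two coordinates and replacing the third by $1$. All these links are flag complexes, so $X$ is non-positively curved.

Call the three edges $(1,1,*)$, $(0,*,0)$ and $(*,0,1)$ of the cube \emph{marked}. They are pairwise disjoint and pairwise non-parallel. By the list above, the link of a vertex over a marked edge is the join of a graph of girth at least $6$ with a discrete set, and the discrete set consists of the directions lying over the marked edge. Every other link is a join of three discrete sets.

By Andreev's theorem \cite{Andreev} there is a compact convex cube in $\mathbb H^3$ with dihedral angle $\pi/3$ along the marked edges and $\pi/2$ along the others, known as a Lambert cube. Indeed, a cube has no prismatic $3$-circuits, and each of its three prismatic $4$-circuits crosses a marked edge. Pull this metric back to $X$. At the end of a marked edge, the link in the Lambert cube is the spherical join of a point and an arc of length $\pi/3$. So every link in $X$ is a spherical join of discrete sets and at most one metric graph with no circuit shorter than $2\pi$. Such a join is $\CAT(1)$, and $X$ is locally $\CAT(-1)$ by the link condition \cite[II.3.15 and II.5.2]{BH}.

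Thus $\Gamma$ is torsion-free, hyperbolic and cocompactly cubulated. By Agol's theorem \cite{Agol} it is virtually special, and so it is residually finite \cite{HW}.
\end{proof}

The links in $Z(A,J)$, $Z(J,A)$ and $Z(J,J)$ are simple bipartite graphs, so these complexes are aspherical too.

\subsection{The twisted subgroups}

We fix the notation
\begin{align*}
H&=\pi_1Z(J,J), & V_1&=\pi_1Z(A,J), & V_2&=\pi_1Z(J,A),\\
N&=N(J,J), & M_1&=N(A,J), & M_2&=N(J,A).
\end{align*}
Note that $H$ and $N$ do not depend on $p$. A line $\ell$ induces maps $\iota^i_\ell\colon H\to V_i$ which commute with $\pi$. They are injective, since the projection $A\to J$ induces left inverses. So $\Gamma$ is the fundamental group of a graph of groups with two vertices and $p^2$ edges. With $\ell_0=\ell_{0,0}$,
\[
\Gamma=\big\langle V_1,V_2,t_\ell \;\big|\; t_{\ell_0}=1,\ \ t_\ell\,\iota_\ell^2(h)\,t_\ell^{-1}=\iota^1_\ell(h)\ \text{ for } h\in H\big\rangle .
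\]
Extend $\pi$ to $\Gamma$ by $\pi(t_\ell)=1$. Let $F_m$, with $m=p^2-1$, be the free group on the $t_\ell$ with $\ell\ne\ell_0$, and let $\tau\colon\Gamma\to F_m$ be the retraction which kills $V_1$ and $V_2$. For a homomorphism $\varphi\colon F_m\to Q$ we define
\[
P_\varphi=\{\gamma\in\Gamma\mid\pi(\gamma)=\varphi(\tau(\gamma))\}.
\]
Choose $h_\ell\in H$ with $\pi(h_\ell)=\varphi(t_\ell)$, taking $h_\ell=1$ when $\varphi(t_\ell)=1$. The elements $x_\ell=\iota^1_\ell(h_\ell)\,t_\ell$ lie in $P_\varphi$, and
\begin{equation}\label{eq:Gamma}
\Gamma=\big\langle V_1,V_2,x_\ell \;\big|\; x_{\ell_0}=1,\ \ x_\ell\,\iota_\ell^2(h)\,x_\ell^{-1}=\iota^1_\ell(h_\ell hh_\ell^{-1})\ \text{ for } h\in H\big\rangle .
\end{equation}

\begin{proposition}\label{prop:graph}
The subgroup $P_\varphi$ is the fundamental group of a graph of groups with the same underlying graph, with vertex groups $M_i$ and edge groups $N$:
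\begin{equation}\label{eq:P}
P_\varphi=\big\langle M_1,M_2,x_\ell \;\big|\; x_{\ell_0}=1,\ \ x_\ell\,\iota_\ell^2(h)\,x_\ell^{-1}=\iota^1_\ell(h_\ell hh_\ell^{-1})\ \text{ for } h\in N\big\rangle .
\end{equation}
In particular it is finitely generated. If $Q$ has no non-trivial finite quotients and $H_2(Q;\Z)=0$, then $\widehat{P_\varphi}\to\widehat\Gamma$ is an isomorphism.
\end{proposition}

\begin{proof}
Each edge group $\iota^1_\ell(H)$ is killed by $\tau$ and mapped onto $Q$ by $\pi$. Hence $\Gamma=P_\varphi\cdot\iota^1_\ell(H)$, and $P_\varphi$ has the same orbits as $\Gamma$ on the Bass--Serre tree. We have $P_\varphi\cap V_i=M_i$ and $P_\varphi\cap\iota^1_\ell(H)=\iota^1_\ell(N)$, and the stable letters of \eqref{eq:Gamma} lie in $P_\varphi$. The structure theorem for groups acting on trees \cite[I.5.4]{Serre} gives \eqref{eq:P}.

Suppose that $Q$ satisfies the extra hypotheses, and let $E$ be a finite group. By Propositions~\ref{prop:BG} and \ref{prop:thick}, every homomorphism $M_i\to E$ extends uniquely to $V_i$, and two homomorphisms $H\to E$ which agree on $N$ are equal. Comparing \eqref{eq:Gamma} with \eqref{eq:P}, we see that every homomorphism $P_\varphi\to E$ extends uniquely to $\Gamma$.
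\end{proof}

\section{Finite presentability}\label{sec:fp}

The presentation \eqref{eq:P} is finite except for the relations of $M_1$ and $M_2$. We show that finitely many of those suffice, provided $\varphi$ takes enough values on enough lines.

\begin{definition}
A homomorphism $\varphi\colon F_m\to Q$ is \emph{$D$-rich} if, for every $u\in Q$ of word length at most $D$, there are two distinct slopes such that $\varphi(t_\ell)=u$ for all lines $\ell$ of those slopes.
\end{definition}

\begin{theorem}\label{thm:fp}
There is an integer $D\ge1$, independent of $p$, such that $P_\varphi$ is finitely presented whenever $\varphi$ is $D$-rich.
\end{theorem}

\subsection{Notation and lemmas}\label{ssec:notation}

We work at the vertex $V_1$. Everything applies equally to $V_2$, with the two coordinates exchanged.

By Proposition~\ref{prop:thick} there are groups $L^0,L^1\ge R$ with an action of $W$ such that, for every typed set $B$, the group $N(B,J)$ is the amalgam along $R$ of copies of $L^{\varepsilon(b)}$, $b\in B$. In particular $L^0*_RL^1$ is finitely generated. Choose finite sets $Y^\varepsilon\subset L^\varepsilon$ which together generate it.

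\begin{lemma}\label{lem:sequence}
We have $L^\varepsilon=\gen{Y^\varepsilon,R}$. The elements of $R$ can be listed, with repetitions, as $r_1,r_2,\dots$ in such a way that for each $j$ there is a type $\varepsilon_j$ with
\begin{equation}\label{eq:admissible}
r_j\in\gen{Y^{\varepsilon_j},r_1,\dots,r_{j-1}}\le L^{\varepsilon_j}.
\end{equation}
\end{lemma}

\begin{proof}
Let $R'$ be the set of elements of $R$ which occur in some finite sequence satisfying \eqref{eq:admissible}. Such sequences can be concatenated, so the subgroup $L'_\varepsilon=\gen{Y^\varepsilon,R'}$ meets $R$ exactly in $R'$. By the normal form theorem, $L'_0*_{R'}L'_1$ embeds in $L^0*_RL^1$ and meets $L^\varepsilon$ exactly in $L'_\varepsilon$. It contains a generating set, so $L'_\varepsilon=L^\varepsilon$ and $R'=R$. As $R$ is countable, concatenation gives the required list.
\end{proof}

Introduce symbols $z_1,z_2,\dots$ standing for $r_1,r_2,\dots$, and let $w_j$ be a word in $Y^{\varepsilon_j}$ and $z_1,\dots,z_{j-1}$ which witnesses \eqref{eq:admissible}. Write the set of all relators of $L^\varepsilon$ in the generators $Y^\varepsilon,z_1,z_2,\dots$ as an increasing union of finite sets $\cK^\varepsilon_k$. We arrange that $\cK^\varepsilon_k$ involves no $z_j$ with $j>k$, and that it contains $z_k^{-1}w_k$ if $\varepsilon_k=\varepsilon$.

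For a typed set $B$, let $\Phi_B$ be the free group on the disjoint union of copies $Y_b$ of $Y^{\varepsilon(b)}$, for $b\in B$. It maps onto $N(B,J)$. A line $\ell$ induces a map $\Phi_J\to\Phi_A$ which lifts $\iota^1_\ell$, and for $f\colon\Phi_A\to G$ we write $f_\ell\colon\Phi_J\to G$ for the composite.

\begin{definition}
A homomorphism $f\colon\Phi_B\to G$ is \emph{$k$-coherent} if there are $g_1,\dots,g_k\in G$ such that, for every $b\in B$, substituting $f(Y_b)$ for $Y^{\varepsilon(b)}$ and $g_j$ for $z_j$ kills $\cK_k^{\varepsilon(b)}$.
\end{definition}

The elements $g_j$ are unique, because
\begin{equation}\label{eq:recursion}
g_j=w_j\big(f(Y_b);g_1,\dots,g_{j-1}\big)\qquad\text{for every $b$ of type $\varepsilon_j$}.
\end{equation}
By the presentation of an amalgam, $f$ factors through $N(B,J)$ if and only if it is $k$-coherent for all $k$.

For $B=J$, define $\zeta_j\in\Phi_J$ recursively by $\zeta_j=w_j(Y_b;\zeta_1,\dots,\zeta_{j-1})$ with $b=2\varepsilon_j$. This element maps to $r_j$. Let $\cR_k\subset\Phi_J$ be the finite set obtained by substituting $Y_b$ and the $\zeta_j$ into $\cK_k^{\varepsilon(b)}$, for all $b\in J$. Then $f\colon\Phi_J\to G$ is $k$-coherent if and only if $f(\cR_k)=1$, and in that case $g_j=f(\zeta_j)$. The sets $\cR_k$ increase, and their union normally generates $\ker(\Phi_J\to N)$.

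The next lemma is the reason for thickening the walls. The lines of two slopes already carry all the relations of the vertex group.

\begin{lemma}\label{lem:transfer}
Let $f\colon\Phi_A\to G$ and $\mu\ne\mu'$. If $f_\ell$ is $k$-coherent for all lines of slopes $\mu$ and $\mu'$, then $f$ is $k$-coherent. Hence so is $f_\ell$ for every line $\ell$.
\end{lemma}

\begin{proof}
For the given lines, let $g^\ell_1,\dots,g^\ell_k$ be the elements attached to $f_\ell$. We show by induction on $j$ that $g^\ell_j$ does not depend on $\ell$. If this holds below $j$, then \eqref{eq:recursion} gives $g_j^\ell=g_j^{\ell'}$ whenever $\ell$ and $\ell'$ share a point of type $\varepsilon_j$. Lemma~\ref{lem:lines} completes the step. Every point of $A$ lies on one of the given lines, so the common values $g_j$ show that $f$ is $k$-coherent.
\end{proof}

We now build a chart adapted to the amalgam. For $s\in S$ choose a lift $\tilde s\in W$. For $y\in Y^\varepsilon$ choose a word $v_{s,y}$ in $Y^\varepsilon$ and the $z_j$ which represents $\tilde sy\tilde s^{-1}$ in $L^\varepsilon$. Define $\psi_s\colon\Phi_J\to\Phi_J$ by sending the copy of $y$ in $Y_b$ to $v_{s,y}(Y_b;\zeta_1,\zeta_2,\dots)$. It induces $\ad_{\tilde s}$ on $N$.

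Fix $k$ so large that the words $v_{s,y}$ involve no $z_j$ with $j>k$, and that the normal closure of $\cR_k$ contains the finite set given by Proposition~\ref{prop:chart}. Then $(\Phi_J,\psi,\cR_k)$ is a chart for $N$. None of these choices involves $p$.

\begin{lemma}\label{lem:step}
Let $f\colon\Phi_A\to G$ be such that $f_\ell$ has depth $n$ for every line $\ell$. Let $w$ be a word of length $n+1$. If $f_\ell\psi_w(\cR_k)=1$ for all lines of two distinct slopes, then the same holds for all lines.
\end{lemma}

\begin{proof}
For any $k$-coherent $f'\colon\Phi_A\to G$, with attached elements $g_j$, define $f'\cdot s\colon\Phi_A\to G$ by sending the copy of $y$ in $Y_a$ to $v_{s,y}(f'(Y_a);g_1,\dots,g_k)$. We have $f'_\ell(\zeta_j)=g_j$ for every line and every $j\le k$, so
\[
(f'\cdot s)_\ell=f'_\ell\,\psi_s .
\]

We use this to define $f\cdot w'$ for the prefixes $w'$ of $w$ in turn, so that $(f\cdot w')_\ell=f_\ell\psi_{w'}$ for all $\ell$. If $w'$ is a proper prefix, then these maps kill $\cR_k$ by the assumption on depth. So $f\cdot w'$ is $k$-coherent by Lemma~\ref{lem:transfer}, and the next letter can be applied. Finally, apply Lemma~\ref{lem:transfer} to $f\cdot w$.
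\end{proof}

\subsection{Proof of Theorem~\ref{thm:fp}}

Crossing an edge of the graph of groups gains depth because of the twist $h_\ell$, and loses depth because of the change of chart. The point is that the loss is bounded independently of $p$.

\begin{proof}[Overview of the proof]
There are four steps.
\begin{enumerate}
\item Choose $D$ larger than the loss caused by a change of chart.
\item Write down a finitely presented group $P_0$ mapping onto $P_\varphi$.
\item Show by induction that the edge maps into $P_0$ have every depth. Each new relation is obtained on the lines of two slopes by crossing those edges, and then on all lines by Lemma~\ref{lem:step}.
\item Conclude that $P_0=P_\varphi$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fp}]
\textbf{Step 1.} For $i=1,2$, Section~\ref{ssec:notation} applied to $V_i$ gives a chart $(\Phi^i,\psi^i,\cR^i)$ for $N$ and a free group $\Phi_A^i$ mapping onto $M_i$. Write $i'=3-i$, and choose maps $\theta^i\colon\Phi^i\to\Phi^{i'}$ lifting the identity of $N$. Let $d$ satisfy Proposition~\ref{prop:compare} for both $\theta^1$ and $\theta^2$, and put $D=d+1$. This does not depend on $p$.

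\textbf{Step 2.} Let $\varphi$ be $D$-rich. For each word $u$ of length $D$ in $S$, let $E^1_u$ consist of the lines of two slopes on which $\varphi(t_\ell)=u$ in $Q$. Let $E^2_u$ consist of the lines of two slopes on which $\varphi(t_\ell)=u^{-1}$.

Let $\Pi$ be the free product of $\Phi^1_A$, $\Phi^2_A$ and the free group on the $x_\ell$. It maps onto $P_\varphi$. We write $f^i$ for the map from $\Phi^i_A$ to any quotient of $\Pi$. We claim that for $\ell\in E^i_u$ there is $g=g(i,u,\ell)\in\Pi$ such that
\begin{equation}\label{eq:cross}
f^i_\ell\,\psi^i_u=\ad_g\circ f^{i'}_\ell\,\theta^i
\end{equation}
as maps $\Phi^i\to P_\varphi$.

Both sides factor through $N$. The left side induces $\iota^i_\ell\circ\ad_{\tilde u}$, where $\tilde u\in H$ is a lift of $u$, and $f^{i'}_\ell\theta^i$ induces $\iota^{i'}_\ell$. If $i=1$, then $\tilde uh_\ell^{-1}\in N$, and by \eqref{eq:P} we can take $g$ to represent $\iota^1_\ell(\tilde uh_\ell^{-1})\,x_\ell$. If $i=2$, then $h_\ell\tilde u\in N$, and we can take $g$ to represent $x_\ell^{-1}\iota^1_\ell(h_\ell\tilde u)$. This proves the claim.

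Let $P_0$ be the quotient of $\Pi$ by the following relations, all of which hold in $P_\varphi$.
\begin{itemize}
\item The relations saying that every $f^i_\ell$ has depth $d$.
\item The equations \eqref{eq:cross}, evaluated on a basis of $\Phi^i$.
\item The relations displayed in \eqref{eq:P}, for $h$ in a finite generating set of $N$, with the elements of $M_i$ written as words in $\Phi^i_A$.
\end{itemize}
There are finitely many of them, so $P_0$ is finitely presented. From now on the $f^i$ take values in $P_0$.

\textbf{Step 3.} We show that all the $f^i_\ell$ have depth $n$, for every $n\ge d$. For $n=d$ this is imposed. Suppose it holds for $n$. Fix $i$ and a word $w$ of length $n+1$, and write $w=uw'$, where $u$ has length $D$ and $w'$ has length $n-d$.

Let $\ell\in E^i_u$. The map $f^{i'}_\ell$ has depth $n$, so $f^{i'}_\ell\theta^i$ has depth $n-d$ by the choice of $d$. By \eqref{eq:cross}, so does $f^i_\ell\psi^i_u$. Therefore
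\[
f^i_\ell\psi^i_w(\cR^i)=(f^i_\ell\psi^i_u)\psi^i_{w'}(\cR^i)=1 .
\]
The set $E^i_u$ consists of all the lines of two slopes, so Lemma~\ref{lem:step} gives the same equation for every line. As $i$ and $w$ were arbitrary, all the $f^i_\ell$ have depth $n+1$.

\textbf{Step 4.} Every $f^i_\ell$ has every depth, so it factors through $N$, and so it is $k$-coherent for all $k$. By Lemma~\ref{lem:transfer}, $f^i$ is $k$-coherent for all $k$, and so it factors through $M_i$. Thus all the relations of the presentation \eqref{eq:P} hold in $P_0$, and the surjection $P_0\to P_\varphi$ is an isomorphism.
\end{proof}

\section{Final results}\label{sec:final}

It remains to see that the groups $P_\varphi$ are not hyperbolic and that there are many of them. We do this in two lemmas and then put everything together.

\begin{lemma}\label{lem:H3}
If $Q$ is infinite and $\varphi$ is $D$-rich, then $H_3(P_\varphi;\Q)$ is infinite-dimensional.
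\end{lemma}

\begin{proof}
All homology is rational. We first show that $H_2(N)=H_2(\overline Z(J,J))$ is infinite-dimensional. Let $\xi$ be a lift of $v_0$ to $\overline Z$. Every vertex of its link has degree at least $2$, so the link contains an embedded cycle. The quarter-squares at $\xi$ along this cycle form a $2$-chain $\Delta$ whose boundary lies on the walls.

For $j,j'\in\{0,1\}\subset J$, let $\Delta_{j,j'}$ be the copy of $\Delta$ over $[o,j]\times[o,j']$. Each edge of its boundary is independent of $j$ or of $j'$. So $\sum(-1)^{j+j'}\Delta_{j,j'}$ is a non-zero $2$-cycle. Different lifts $\xi$ give cycles with no square in common, and $\overline Z(J,J)$ has no $3$-cells. This proves the assertion.

By Proposition~\ref{prop:graph} there is an exact sequence
\[
H_3(P_\varphi)\longrightarrow\bigoplus_\ell H_2(N)\xrightarrow{\ \partial\ }H_2(M_1)\oplus H_2(M_2).
\]
Let $\mu\ne\mu'$ be slopes on which $\varphi(t_\ell)=1$. For these lines $h_\ell=1$, so the edge maps are the $\iota^i_\ell$. The lines of one slope send a square of $\overline Z(J,J)$ to its $p$ copies in $\overline Z(A,J)$, each exactly once, and likewise in $\overline Z(J,A)$. Hence $\sum_c(\iota^i_{\ell_{\mu,c}})_*$ does not depend on $\mu$, even on $2$-chains.

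Given $\omega\in H_2(N)$, the element with coordinate $\omega$ on the lines of slope $\mu$, $-\omega$ on those of slope $\mu'$ and $0$ elsewhere therefore lies in $\ker\partial$. So $\ker\partial$ is infinite-dimensional, and it is a quotient of $H_3(P_\varphi)$.
\end{proof}

\begin{lemma}\label{lem:conjugate}
If $P_\varphi$ and $P_{\varphi'}$ are conjugate in $\Gamma$, then $\varphi'=\ad_c\circ\varphi$ for some $c\in Q$.
\end{lemma}

\begin{proof}
Since $\Gamma=V_1P_\varphi$, we may assume that $P_{\varphi'}=\gamma P_\varphi\gamma^{-1}$ with $\gamma\in V_1$. Put $c=\pi(\gamma)$. As $\tau(\gamma)=1$, every $x\in P_{\varphi'}$ satisfies
\[
\varphi'(\tau(x))=\pi(x)=c\,\varphi(\tau(x))\,c^{-1}.
\]
The lemma follows, because $\tau(P_{\varphi'})=F_m$.
\end{proof}

\setcounter{thmx}{0}
\begin{thmx}
Let $Q$ be an infinite group of type $F_3$. There is a compact non-positively curved cube complex of dimension $3$ whose fundamental group $\Gamma$ is hyperbolic and residually finite, together with surjections $\pi\colon\Gamma\to Q$, $\tau\colon\Gamma\to F_m$ and $\varphi_q\colon F_m\to Q$ for $q\in Q$, such that the subgroups
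\[
P_q=\{\gamma\in\Gamma \mid \pi(\gamma)=\varphi_q(\tau(\gamma))\}
\]
are finitely presented and pairwise non-conjugate, and $H_3(P_q;\Q)$ is infinite-dimensional for every $q$.

If moreover $Q$ has no non-trivial finite quotients and $H_2(Q;\Z)=0$, then every $\widehat{P_q}\to\widehat\Gamma$ is an isomorphism, and each isomorphism type occurs among the $P_q$ only finitely often.
\end{thmx}

\begin{proof}
Let $D$ be given by Theorem~\ref{thm:fp}, and let $U$ be the ball of radius $D$ in $Q$. Choose a prime $p\ge5$ with $p>2|U|$, and let $X$, $\Gamma$, $\pi$ and $\tau$ be as in Section~\ref{sec:hyperbolic}. The assertions about $X$ and $\Gamma$ are Proposition~\ref{prop:curvature}.

Assign disjoint pairs of slopes to the elements of $U$, giving the slope $0$ to the identity. At least one slope is left over, and we pick a line $\ell_*$ of such a slope. Define $\varphi_q(t_\ell)=u$ if the slope of $\ell$ is assigned to $u$. Put $\varphi_q(t_{\ell_*})=q$, and $\varphi_q(t_\ell)=1$ for the remaining lines. Each $\varphi_q$ is surjective and $D$-rich. So $P_q=P_{\varphi_q}$ is finitely presented by Theorem~\ref{thm:fp}, and has infinite-dimensional $H_3$ by Lemma~\ref{lem:H3}.

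Suppose that $P_q$ and $P_{q'}$ are conjugate, and let $c$ be given by Lemma~\ref{lem:conjugate}. Evaluating on the lines of the assigned slopes shows that $c$ commutes with $U\supset S$, so it is central. Evaluating on $\ell_*$ then gives $q=q'$.

Under the extra hypotheses, $\widehat{P_q}\to\widehat\Gamma$ is an isomorphism by Proposition~\ref{prop:graph}. The same proposition, applied to the trivial map $\varphi$, shows that $\ker\pi$ is finitely generated. It is an infinite normal subgroup of infinite index in $\Gamma$, and $P_q$ maps onto $F_m$. So $P_q$ is one-ended by Lemma~\ref{lem:oneended}. As the $P_q$ are pairwise non-conjugate, Theorem~\ref{thm:delzant} shows that only finitely many of them are isomorphic to any given one.
\end{proof}

\begin{thmx}
There is a torsion-free, residually finite hyperbolic group $\Gamma$ of cohomological dimension $3$ containing infinitely many pairwise non-isomorphic finitely presented subgroups, none of them hyperbolic, whose inclusions induce isomorphisms of profinite completions.

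In particular, hyperbolicity is not a profinite property of finitely presented residually finite groups.
\end{thmx}

\begin{proof}
Let $Q$ be Higman's group
\[
\langle a,b,c,d\mid aba^{-1}=b^2,\ bcb^{-1}=c^2,\ cdc^{-1}=d^2,\ dad^{-1}=a^2\rangle .
\]
It is infinite and has no non-trivial finite quotients \cite{Higman}. This presentation is aspherical and $H_2(Q;\Z)=0$ \cite[Section 1]{Bridson11}. So both parts of Theorem~\ref{intro:general} apply, and the groups $P_q$ fall into infinitely many isomorphism types.

They are residually finite, being subgroups of $\Gamma$. None of them is hyperbolic, since a hyperbolic group has finite-dimensional rational homology in each degree. Finally, $\Gamma$ has a $3$-dimensional classifying space and a subgroup with $H_3\ne0$, so its cohomological dimension is $3$.
\end{proof}

\end{document}
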